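\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\Res}{Res}

\title[Euler integrals for arbitrary root systems]
{Baker--Akhiezer and hypergeometric functions of arbitrary root systems as Euler integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An integral formula with an elementary integrand is given for the Baker--Akhiezer function of an arbitrary finite Coxeter group with constant multiplicity, together with a trigonometric version for an arbitrary reduced root system. For complex multiplicity the same integrals provide bases of solutions of the Bessel and Heckman--Opdam hypergeometric systems, including those of exceptional type. As a consequence, all irreducible representations of the equal parameter Hecke algebras at roots of unity are of geometric origin.
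\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite Coxeter group acting in the complexified Euclidean space $V=\C^r$ without non-zero fixed vectors. Let $R_+$ be a set of unit normals to its $N$ mirrors and $\delta(x)=\prod_{\alpha\in R_+}(\alpha,x)$. For a positive integer $m$ the Calogero--Moser equation
\begin{equation}\label{CM}
\Big(\Delta-\sum_{\alpha\in R_+}\frac{m(m+1)}{(\alpha,x)^2}\Big)\psi=(\lambda,\lambda)\psi
\end{equation}
has a distinguished solution, the {\em Baker--Akhiezer (BA) function} \cite{CV,VSC,CFV}
\begin{equation}\label{BA}
\psi_m(x,\lambda)=e^{(\lambda,x)}\sum_{l=0}^{mN}c_l(x,\lambda),\qquad c_0=1.
\end{equation}
Here $c_l$ is homogeneous of degree $-l$ both in $x$ and in $\lambda$, and $\delta(x)^m\delta(\lambda)^mc_l$ is a polynomial. For $k=-m$ and for $k=m+1$ conjugation by $\delta^k$ turns the operator in (\ref{CM}) into
\begin{equation}\label{L}
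L_k=\Delta+2k\sum_{\alpha\in R_+}\frac{\partial_\alpha}{(\alpha,x)}.
\end{equation}
For arbitrary complex $k$ the eigenfunctions of $L_k$ and of its trigonometric version are the subject of the theory of Bessel and hypergeometric functions of Heckman and Opdam \cite{HO,O88,O93}.

For the symmetric group these functions are given by integrals of Euler type, in which $k$ enters only through the exponents \cite{KK,AMOS,OO}. Felder and Veselov \cite{FV} found such formulas for the BA function, as an iterated residue and as a Selberg-type integral, and indicated an extension to type $BC$. These integrals are built by adding one particle at a time, and the kernel function used for this has no known analogue for the exceptional groups.

For a general root system much less is available. Harish-Chandra's integrals cover the multiplicities of symmetric spaces, and there are explicit formulas for the dihedral groups \cite{Xu,DL}. For $k\ge0$ the Bessel and hypergeometric functions are Laplace transforms of positive measures \cite{Ro,MS}, but these measures are not explicit. Etingof and Varchenko \cite{EV} showed that the Dunkl connections have the formal properties of Gauss--Manin connections. Actual integral solutions were known for special representations of $W$, such as the reflection representation \cite{Gi,CHL} and the zero weight spaces of small modules \cite{FMTV,TL}. To the best of our knowledge, no Euler integral for the eigenfunctions with general $k$ was known for $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ or $H_4$.

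In this paper we give one formula which is valid for all $W$ and all complex $k$, and a parallel formula for all reduced root systems in the trigonometric case. The multiplicity is assumed to be the same for all roots. For the simply-laced root systems and for $H_3$, $H_4$ this is no restriction.

The integral is taken over polynomial curves in $V/W$ with marked points on their preimages in $V$. These preimages are the cameral curves from the theory of Hitchin systems \cite{Do}. In type $A$ the marked points are analogous to Sklyanin's separated variables \cite{Sk}, and the twist by their product was suggested by the semi-invariant $\det(e,Xe,X^2e,\dots)$ in the Hamiltonian reduction for the Calogero--Moser system \cite{EG}. The proof uses none of these theories. It rests on one identity (Theorem \ref{main}), which replaces the kernel identity of \cite{FV} and is obtained by residue calculations in the spirit of Rauch's variational formulas \cite{Ra}.

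\section{Rational case}

The operator $L_k$ belongs to a family of commuting $W$-invariant operators $D_q$, labelled by the invariant polynomials $q$ and depending polynomially on $k$. The {\em Bessel system}
\begin{equation}\label{Bessel}
D_q\Psi=q(\lambda)\Psi,\qquad q\in\C[V]^W,
\end{equation}
has $|W|$ linearly independent solutions near each regular point $x$ \cite{O93}. For $k=-m$ one of them is $\delta(x)^m\psi_m$ \cite{VSC}.

Let $p=(p_1,\dots,p_r)$ be basic invariants of degrees $d_1,\dots,d_r$, and fix a regular vector $\mu\in V$. Denote by $B_x$ the affine space of $r$-tuples of polynomials $P=(P_1(z),\dots,P_r(z))$ of the form
$$
P_i(z)=p_i(x)+\dots+p_i(-\mu)z^{d_i}.
$$
Its dimension is $\sum(d_i-1)=N$. Since $dp$ is invertible at $-\mu$, the conditions
$$
\deg\big(P_i(z)-p_i(t-z\mu)\big)\le d_i-2,\qquad i=1,\dots,r,
$$
determine a vector $t=t(P)\in V$, which depends linearly on the subleading coefficients of $P$.

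We add one marked point for each root. Let $Y_x$ be the smooth part of the $2N$-dimensional variety
$$
\big\{\,P\in B_x,\ (z_\alpha,v_\alpha)\in\C^*\times V\ :\ p(v_\alpha)=P(z_\alpha),\ \alpha\in R_+\big\},
$$
and consider on it the form
\begin{equation}\label{Omega}
\Omega_k=\bigwedge_{\alpha\in R_+}\frac{z_\alpha^{-k-1}}{2\pi i}\,dz_\alpha\wedge d(\alpha,v_\alpha).
\end{equation}
The line $x-z\mu$ meets the mirrors at $z=\zeta_\alpha=(\alpha,x)/(\alpha,\mu)$. For generic $x$ these numbers are distinct and non-zero, and we have the point
$$
o_x:\qquad P(z)=p(x-z\mu),\quad z_\alpha=\zeta_\alpha,\quad v_\alpha=x-\zeta_\alpha\mu.
$$
We will see that for regular $\lambda$ it is a non-degenerate critical point of the function $\tau=(\lambda,t)$ on $Y_x$, with critical value $(\lambda,x)$.

The cycle of integration $\Gamma_x$ is the corresponding Lefschetz thimble. The map $\tau$ is a fibration outside a finite set of values. Join $(\lambda,x)$ to $-\infty$ by a piecewise linear path which avoids the other exceptional values, has strictly decreasing real part and is eventually horizontal. Then $\Gamma_x$ is the union of the vanishing cycles $S_\tau$ transported along this path. An integral over $\Gamma_x$ is taken first over $S_\tau$ and then over $\tau$.

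\begin{thm}\label{rat}
Let $W$ be any finite Coxeter group, $k\in\C$ and $\lambda$ regular. For generic $x$ the integral
\begin{equation}\label{int}
\Psi_k(x,\lambda)=\int_{\Gamma_x}e^{(\lambda,t)}\,\Omega_k
\end{equation}
converges and satisfies the Bessel system (\ref{Bessel}). For a suitable orientation of $\Gamma_x$,
\begin{equation}\label{asym}
\Psi_k(x,\Lambda\lambda)\sim\frac{\delta(\mu)^k}{\delta(x)^k\,\delta(\Lambda\lambda)}\,e^{\Lambda(\lambda,x)},\qquad\Lambda\to+\infty.
\end{equation}
The integrals over the thimbles $\Gamma_{wx}$, $w\in W$, form a basis of solutions.
\end{thm}

Note that $Y_{wx}=Y_x$, so the basis consists of the integrals of one and the same form over $|W|$ cycles.

\begin{corollary}\label{ratBA}
For any finite Coxeter group and any positive integer $m$ the BA function (\ref{BA}) is given by
$$
\psi_m(x,\lambda)=\frac{\delta(\lambda)\,\delta(\mu)^m}{\delta(x)^m}\int_{\Gamma_x}e^{(\lambda,t)}\,\Omega_{-m}
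=\frac{\delta(\lambda)\,\delta(x)^{m+1}}{\delta(\mu)^{m+1}}\int_{\Gamma_x}e^{(\lambda,t)}\,\Omega_{m+1}.
$$
\end{corollary}

As in \cite{FV}, the two formulas are exchanged by $m\to-1-m$. Expanding the integral at the critical point, one also obtains every coefficient $c_l$ as a finite sum of iterated residues, see (\ref{series}) below.

\section{Trigonometric case}

Let now $R\subset V$ be a reduced crystallographic root system with Weyl group $W$, coroot lattice $Q^\vee$ and fundamental weights $\omega_i$. Let $\rho$ be the half-sum of the positive roots. In this case
$$
L_k=\Delta+k\sum_{\alpha\in R_+}\coth\frac{(\alpha,x)}2\,\partial_\alpha,\qquad
\delta(x)=\prod_{\alpha\in R_+}\big(1-e^{-(\alpha,x)}\big).
$$
Again $L_k$ belongs to a commutative family $D_q$, polynomial in $k$. The {\em hypergeometric system}
\begin{equation}\label{HOsys}
D_q\Psi=q(\lambda+k\rho)\Psi,\qquad q\in\C[V]^W,
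\end{equation}
has rank $|W|$ and contains the equation $L_k\Psi=(\lambda,\lambda+2k\rho)\Psi$ \cite{HO,O88}. For $k=-m$ it has a non-zero solution $\Phi_m(x,\lambda)$, the trigonometric BA function, which is $e^{(\lambda,x)}$ times a polynomial in $\lambda$ with coefficients rational in the $e^{(\alpha,x)}$ \cite{O88,VSC}.

On the torus $T=V/2\pi iQ^\vee$ the basic invariants are
$$
p_i(v)=\sum_{\omega\in W\omega_i}e^{(\omega,v)}.
$$
Fix a regular dominant $\mu\in Q^\vee$ and replace the line $x-z\mu$ by the curve $x+\mu\log(1-z)$ in $T$. It meets the mirrors at the solutions of the equations
$$
e^{(\alpha,x)}(1-z)^{(\alpha,\mu)}=1,\qquad\alpha\in R_+.
$$
There are $n=2(\rho,\mu)$ such points $\zeta_1,\dots,\zeta_n$, and for generic $x$ they are distinct and non-zero. Let $\nu_j=\alpha/|\alpha|$, where $\alpha$ is the root corresponding to $\zeta_j$.

Let $B_x$ be the space of $r$-tuples of Laurent polynomials
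$$
P_i(z)=\sum_{l=(w_0\omega_i,\mu)}^{(\omega_i,\mu)}b_{il}\,(1-z)^l,\qquad P_i(0)=p_i(x),
$$
with non-zero top coefficients $b_i=b_{i,(\omega_i,\mu)}$. Here $w_0$ is the longest element of $W$, so $\dim B_x=n$. We define $t=t(P)\in T$ by $e^{(\omega_i,t)}=b_i$. Let $Y_x$ be the smooth part of the variety
$$
\big\{\,P\in B_x,\ (z_j,v_j)\in(\C\setminus\{0,1\})\times T\ :\ p(v_j)=P(z_j),\ j=1,\dots,n\big\},
$$
and put
$$
\Omega_k=\bigwedge_{j=1}^n\frac{z_j^{-k-1}}{2\pi i}\,dz_j\wedge d(\nu_j,v_j).
$$
The curve $x+\mu\log(1-z)$ with the marked points $z_j=\zeta_j$ gives a point $o_x\in Y_x$. We define the thimble $\Gamma_x$ as before, using the function $\tau=(\rho,t)=\log(b_1\cdots b_r)$. Its exceptional values form a finite set modulo $2\pi i$.

\begin{thm}\label{trig}
Let $R$ be any reduced root system, $k\in\C$, $\lambda_0\in V$, and let $x$ be generic. For $\lambda=\lambda_0+\Lambda\rho$ with sufficiently large $\Lambda>0$ the integral
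\begin{equation}\label{inttrig}
\Psi_k(x,\lambda)=\int_{\Gamma_x}\prod_{i=1}^rb_i^{(\lambda,\alpha_i^\vee)}\,\Omega_k
\end{equation}
converges and satisfies the hypergeometric system (\ref{HOsys}). For a suitable orientation,
$$
\Psi_k(x,\lambda)\sim\frac{e^{(\lambda,x)}}{\delta(x)^k\prod_j(\lambda,\nu_j)},\qquad\Lambda\to+\infty.
$$
The integrals over the thimbles $\Gamma_{wx}$, $w\in W$, form a basis of solutions.
\end{thm}

Here $\alpha_i^\vee$ are the simple coroots, so the product in (\ref{inttrig}) is $e^{(\lambda,t)}$. The integrand is thus an algebraic form multiplied by complex powers of coordinates.

\begin{corollary}\label{trigBA}
For $k=-m$ the integral (\ref{inttrig}) equals $C(\lambda)\Phi_m(x,\lambda)$ with a non-zero factor $C(\lambda)$ independent of $x$.
\end{corollary}

\section{Monodromy}

We return to the rational case. The monodromy of the Bessel system on the regular part of $V/W$ factors through the Hecke algebra $\mathcal H_k$ with the quadratic relations $(T_s-1)(T_s+e^{-2\pi ik})=0$ \cite{O93}. Let $\mathcal L_k$ be the rank one local system on $Y_x$ spanned by $\prod z_\alpha^{-k}$.

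\begin{thm}\label{mon}
Over a Zariski open subset of $V/W$, the local system of solutions of (\ref{Bessel}) with regular $\lambda$ is a subquotient of the Gauss--Manin local system
\begin{equation}\label{GM}
H_{2N}\big(Y_x,\ Y_x\cap\{\tau=-c\};\ \mathcal L_k\big),\qquad c\gg0.
\end{equation}
The same is true of the local system defined by any irreducible $\mathcal H_k$-module.
\end{thm}

For rational $k$ the system $\mathcal L_k$ has finite order. Then (\ref{GM}) is obtained from constant sheaves by direct images, nearby cycles at $\tau=\infty$ and passing to subquotients. In this sense all irreducible representations of the equal parameter Hecke algebra of any finite Coxeter group at a root of unity are of geometric origin.

\section{Proofs: main identity}

We treat both cases at once. In the rational case put
$$
\varphi^0(z)=x-z\mu,\qquad\sigma(v)=\sum_{\alpha\in R_+}\frac{\alpha}{(\alpha,v)},\qquad\rho=0,\qquad n=N,
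$$
and number the $\zeta_\alpha$ and the roots as $\zeta_j$ and $\nu_j$. In the trigonometric case put
$$
\varphi^0(z)=x+\mu\log(1-z),\qquad\sigma(v)=\frac12\sum_{\alpha\in R_+}\alpha\coth\frac{(\alpha,v)}2.
$$
Then $L_k=\Delta+2k(\sigma(x),\nabla)$ and $\nabla\log\delta=\sigma-\rho$. Throughout, $x$ stays near a fixed generic point and $P\in B_x$ stays near $P^0=p(\varphi^0)$.

\subsection{Periods}
Choose small discs $D_j'\Subset D_j$ around the points $\zeta_j$. The $D_j$ are disjoint and do not contain $0$, nor $1$ in the trigonometric case. Put
$$
U=\mathbb P^1\setminus\bigcup\overline{D_j'},\qquad A_j=U\cap D_j.
$$
Over $U$ the curve $\varphi^0$ avoids the mirrors. Hence the equation $p(\varphi)=P$ has a unique solution $\varphi(z)$ close to $\varphi^0(z)$, and $\varphi-\varphi^0$ is holomorphic on $U$. At $z=\infty$, and at $z=1$ in the trigonometric case, one applies the implicit function theorem after dividing $P_i$ by the extreme power of $z$ or of $1-z$. We have
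$$
\varphi(0)=x,\qquad(\varphi-\varphi^0)(\infty)=t-x.
$$

The point $\varphi^0(\zeta_j)$ lies on exactly one mirror. On $A_j$ let $y_j(z)$ be the signed distance from $\varphi(z)$ to this mirror, measured along $\nu_j$. The superscript $\perp$ will denote the component orthogonal to $\nu_j$. Near $\varphi^0(\zeta_j)$ the map $p$ is the quotient by one reflection. Therefore $y_j^2$ and $\varphi^\perp$ extend holomorphically to $D_j$, while $y_j$ has no zeros in $A_j$.

Write $\oint_j$ for $(2\pi i)^{-1}$ times the integral over a circle in $A_j$, and fix a branch of $g(z)=z^{-k}$ in each $D_j$. Define
$$
a_j=\oint_jg\,y_j\,\frac{dz}z,\qquad
\langle X,\tilde X\rangle_j=\oint_j(X,\tilde X)\frac{dz}z,\qquad
a_j[X]=\langle g\nu_j,X\rangle_j.
$$
We will often use the residue theorem in the form
\begin{equation}\label{res}
F(0)+\sum_j\oint_jF\,\frac{dz}z=F(\infty),
\end{equation}
valid for $F$ holomorphic outside the circles. If $F$ has poles there, the residues of $F\,dz/z$ are added to the left-hand side.

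Consider two spaces of $V$-valued holomorphic functions on $A_j$:
\begin{align*}
\E_j&=\{X:\ y_j\,(\nu_j,X)\text{ and }X^\perp\text{ extend holomorphically to }D_j\},\\
\E_j^*&=\{X:\ (\nu_j,X)/y_j\text{ and }X^\perp\text{ extend holomorphically to }D_j\}.
\end{align*}
Each is the annihilator of the other with respect to $\langle\ ,\ \rangle_j$, and $\E_j^*\subset\E_j$. Gluing the $\E_j$ to the trivial bundle over $U$ gives a vector bundle $\E$ on $\mathbb P^1$. If $\partial$ is a derivative with respect to the parameters $(x,P)$, then $\partial\varphi$ is a global section of $\E$, and
$$
\partial\varphi(0)=\partial x,\qquad\partial\varphi(\infty)=\partial t,\qquad a_j[\partial\varphi]=\partial a_j.
$$

\begin{lemma}\label{coord}
The periods $a_1,\dots,a_n$ are coordinates on $B_x$ near $P^0$, and
\begin{equation}\label{t}
t=x+\sum_j\zeta_j^k\,\nu_j\,a_j+O(a^2).
\end{equation}
If $a_j=0$, then $y_j$ extends holomorphically to $D_j$. There is a unique meromorphic section $X$ of $\E$ with prescribed principal part at a point of $U\setminus\{0\}$ and prescribed values of $X(0)$ and of all $a_j[X]$.
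\end{lemma}

\begin{proof}
At $P^0$ the function $y_j$ is holomorphic in $D_j$ with a simple zero at $\zeta_j$. So $\E$ is the sheaf of $V$-valued functions with at most simple poles at the $\zeta_j$ and residues along $\nu_j$. The sections vanishing at $0$ have the basis $\nu_jz/(z-\zeta_j)$. The $j$-th of them has value $\nu_j$ at infinity, and its only non-zero period is $a_j=\zeta_j^{-k}$. The map $\partial P\mapsto\partial\varphi$ from the tangent space of $B_x$ to these sections is injective, and hence bijective, as $\dim B_x=n$. This proves the first claim and (\ref{t}).

The discriminant of the two zeros of $y_j^2$ in $D_j$ has non-zero differential at $P^0$, because the $j$-th basic section changes $y_j^2(\zeta_j)$. Where the discriminant vanishes, $y_j$ is holomorphic in $D_j$ and so $a_j=0$. The two smooth hypersurfaces therefore coincide near $P^0$.

Finally, at $P^0$ we have $H^1(\mathbb P^1,\E(-0))=0$, and the periods map $H^0(\mathbb P^1,\E(-0))$ isomorphically onto $\C^n$. Both properties are open, and they imply the last claim.
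\end{proof}

From now on we use the coordinates $(x,a)$. We write $\partial_j=\partial/\partial a_j$, and the operators $\nabla$, $\Delta$, $L_k$ act on $x$ at fixed $a$.

\subsection{The Green function}
For $w\in U$ let
$$
G(z,w)=\frac z{z-w}\,\mathrm{Id}+G_1(z,w)
$$
be the matrix whose columns are meromorphic sections of $\E$ in $z$ with zero periods, such that $G_1$ is holomorphic in $z\in U$ and $G_1(0,w)=0$. If $w\in A_j$, the $j$-th period is taken over a circle which does not enclose $w$. By Lemma \ref{coord} the matrix $G_1$ exists, is unique and depends holomorphically on $w\in U$ and on the parameters. Uniqueness also gives
\begin{equation}\label{Gends}
G(z,\infty)=0,\qquad G(z,0)v=(v,\nabla)\varphi(z)\quad\text{for }v\in V.
\end{equation}

\begin{lemma}\label{dual}
For fixed $z\in U$ and $\xi\in V$ the function
$$
w\mapsto G(z,w)^T\xi-(\xi,\partial_j\varphi(z))\,g(w)\,\nu_j
$$
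belongs to $\E_j^*$, apart from the pole at $w=z$ if $z\in A_j$.
\end{lemma}

\begin{proof}
Let $X\in\E_j$ and $Z(z)=\oint_jG(z,w)X(w)\,dw/w$, where the circle does not enclose $z$. Then $Z$ is holomorphic on $U$ and $Z(0)=0$. For $l\ne j$ it lies in $\E_l$ and $a_l[Z]=0$. For $z\in A_j$, move the circle across $z$. This gives $Z=X+Z^{\rm in}$, where $Z^{\rm in}$ is the same integral over a circle enclosing $z$. Since $Z^{\rm in}\in\E_j$ and $a_j[Z^{\rm in}]=0$, Lemma \ref{coord} gives $Z=a_j[X]\,\partial_j\varphi$. Taking the scalar product with $\xi$, we see that the function in question annihilates $\E_j$.
\end{proof}

Put $H=(\lambda,t)$, $h_j=\partial_jH$ and $M(w)=G(\infty,w)^T\lambda$. The function $M$ is holomorphic on $U$. By (\ref{Gends}) and Lemma \ref{dual},
\begin{equation}\label{M}
M(0)=\nabla H,\qquad M(\infty)=\lambda,\qquad M=h_jg\nu_j+M_j\ \text{ on }A_j,
\end{equation}
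where $M_j\in\E_j^*$. We write $(\nu_j,M_j)=u_jy_j$ with $u_j$ holomorphic in $D_j$, and set
$$
m_j=a_j[M].
$$
The function $m_j$ is linear in $\lambda$. By Lemma \ref{coord} it vanishes when $a_j=0$.

\subsection{The identity}

\begin{thm}\label{main}
For every $k\in\C$ and $\lambda\in V$,
\begin{equation}\label{ident}
\big(L_k-(\lambda,\lambda+2k\rho)\big)e^{H}=-2\sum_{j=1}^n\partial_j\big(m_je^H\big).
\end{equation}
\end{thm}

\begin{proof}
We have to prove the two relations
\begin{align}
(\nabla H,\nabla H)-(\lambda,\lambda)&=-2\sum_jm_jh_j,\label{E}\\
\Delta H+2\sum_j\partial_jm_j&=2k(\rho,\lambda)-2k(\sigma(x),\nabla H).\label{T}
\end{align}
For (\ref{E}) apply (\ref{res}) to $F=(M,M)$. The functions $g^2$ and $(M_j,M_j)$ are holomorphic in $D_j$, so $\langle M,M\rangle_j=2h_jm_j$, as required.

For (\ref{T}) we show that both sides are equal to
\begin{equation}\label{J}
2\sum_j\oint_ju_j\,\frac{dy_j}{y_j}.
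\end{equation}

{\em The right-hand side.} The function $S(z)=\sigma(\varphi(z))$ is holomorphic on $U$, with $S(0)=\sigma(x)$ and $S(\infty)=\rho$. The vector field $\sigma$ is equivariant under the reflection in the $j$-th mirror. Hence on $A_j$
$$
S=\nu_j/y_j+S_j,\qquad S_j\in\E_j^*.
$$
Apply (\ref{res}) to $F=(M,zS'-kS)$, where the prime denotes $d/dz$. Since $zg'=-kg$, the term $h_jg\nu_j$ of $M$ contributes
\begin{equation}\label{twist}
h_j\oint_jg\,\Big(\nu_j,S'-\frac kzS\Big)dz=h_j\oint_jd\big(g\,(\nu_j,S)\big)=0.
\end{equation}
The functions $(M_j,S)$ and $(M_j,S_j')$ are holomorphic in $D_j$, the second because $y_jy_j'$ is. So the term $M_j$ contributes $-\oint_ju_j\,dy_j/y_j$. As $F(0)=-k(\nabla H,\sigma(x))$ and $F(\infty)=-k(\lambda,\rho)$, the right-hand side of (\ref{T}) equals (\ref{J}).

{\em The left-hand side.} Let $\partial$ be any of the partial derivatives in $(x,a)$. By (\ref{M}) we have $\partial M(\infty)=0$, and on $A_j$
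$$
\partial M\equiv(\partial h_j)\,g\nu_j+u_j\,(\partial y_j)\,\nu_j\pmod{\E_j^*}.
$$
Apply (\ref{res}) to $F(z)=(G(z,w)v,\partial M(z))$, which has a pole at $z=w$. The columns of $G$ lie in $\E_j$ and have zero periods, so
\begin{equation}\label{dM}
\partial M(w)=-\sum_j\oint_ju_j(z)\,\partial y_j(z)\,G(z,w)^T\nu_j\,\frac{dz}z,
\end{equation}
where the circles do not enclose $w$. By continuity this holds for $w=0$ as well.

For $z\in\bigcup A_j$ put
$$
X_l(z)=\oint_lg(w)\,G(z,w)\nu_l\,\frac{dw}w,
$$
where the circle encloses $z$ if $z\in A_l$. We have $\Delta H=\operatorname{div}M(0)$ and $\partial_lm_l=a_l[\partial_lM]$. Therefore (\ref{dM}) and (\ref{Gends}) give
\begin{equation}\label{trace}
\Delta H+2\sum_l\partial_lm_l=-\sum_j\oint_ju_j(z)K_j(z,z)\,\frac{dz}z,
\end{equation}
where for $z,\tilde z\in A_j$
$$
K_j(z,\tilde z)=(\nabla y_j(z),\nabla y_j(\tilde z))+\sum_l\Big(\partial_ly_j(z)\,(\nu_j,X_l(\tilde z))+(\nu_j,X_l(z))\,\partial_ly_j(\tilde z)\Big).
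$$

To compute $K_j$, take $z\ne\tilde z$ and apply (\ref{res}) in the variable $w$ to
$$
F(w)=\big(G(z,w)^T\nu_j,\ G(\tilde z,w)^T\nu_j\big),
$$
with the $j$-th circle enclosing both $z$ and $\tilde z$. By (\ref{Gends}), $F(\infty)=0$ and $F(0)$ is the first term of $K_j$. On $A_l$ split each of the two factors according to Lemma \ref{dual}. The cross terms give the $l$-th summand of $K_j$. The product of the two terms containing $g$ integrates to zero. The product of the two $\E_l^*$-parts contributes only for $l=j$, through its poles at $w=z$ and $w=\tilde z$. The result is
$$
K_j(z,\tilde z)=G_j(z,\tilde z)+G_j(\tilde z,z),\qquad
G_j(z,w)=(\nu_j,G(z,w)\nu_j)-\partial_jy_j(z)\,g(w).
$$
Apart from the pole $z/(z-w)$, the function $y_j(z)G_j(z,w)/y_j(w)$ extends holomorphically to $D_j$ in each variable. In $z$ this follows from the definition of $G$, and in $w$ from Lemma \ref{dual}. Thus
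$$
G_j(z,w)=\frac{y_j(w)}{y_j(z)}\Big(\frac z{z-w}+r_j(z,w)\Big)
$$
with $r_j$ holomorphic in $D_j\times D_j$. Letting $\tilde z\to z$ we obtain
$$
K_j(z,z)=1-2z\,\frac{y_j'(z)}{y_j(z)}+2r_j(z,z).
$$
Substituting this into (\ref{trace}) gives (\ref{J}).
\end{proof}

\section{Proofs: from the identity to the integrals}

\subsection{The critical point}
Let $\eta_j$ be the signed distance from $v_j$ to the $j$-th mirror. Near $o_x$ the equations $p(v_j)=P(z_j)$ read
$$
v_j^\perp=\varphi^\perp(z_j),\qquad\eta_j^2=y_j^2(z_j).
$$
Give $z-\zeta_j$ weight $1$ and the $a_l$ weight $2$. By the proof of Lemma \ref{coord},
$$
y_j^2(z)=\kappa_j^2(z-\zeta_j)^2+2\kappa_j\zeta_j^{k+1}a_j+(\text{terms of weight}\ge3),\qquad\kappa_j\neq0.
$$
So $o_x$ is a smooth point with local coordinates $(z_j,\eta_j)$, and the expansion of $a_j$ begins with a non-degenerate quadratic form in $z_j-\zeta_j$ and $\eta_j$. By (\ref{t}), for each regular $\xi\in V$ the function $(\xi,t)$ has a non-degenerate critical point at $o_x$ with value $(\xi,x)$.

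Near $o_x$ the fibre of $Y_x\to B_x$ is a product of $n$ annuli, and the core circle of the $j$-th annulus shrinks to a point when $a_j=0$. The $j$-th factor of $\Omega_k$ is $-(2\pi i)^{-1}d(g(z_j)\eta_j\,dz_j/z_j)$. Hence the integral of $\Omega_k$ over the product of the core circles is $\pm da_1\wedge\dots\wedge da_n$. The union of these tori over a neighbourhood of the vertex in the real orthant $\{\zeta_j^k(\xi,\nu_j)a_j\le0\}$ represents the local thimble of $(\xi,t)$.

It follows that the stationary phase expansion of $\int e^{(\lambda,t)}\Omega_k$ at $o_x$ is the expansion of $\int e^Hda$ over this orthant. With $h_j^0=\zeta_j^k(\lambda,\nu_j)$ it is the formal series
\begin{equation}\label{series}
\I_k=e^{(\lambda,x)}\sum_{l\in\mathbb Z_{\ge0}^n}\ \prod_j\frac{(-1)^{l_j}\,l_j!}{(h_j^0)^{l_j+1}}\
\Res_{a=0}\ e^{(\lambda,t-x)-\sum h_j^0a_j}\prod_j\frac{da_j}{a_j^{l_j+1}}.
\end{equation}
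The exponent under the residue is $O(a^2)$, so only finitely many $l$ contribute to each degree in $\lambda$. The leading term is $e^{(\lambda,x)}/\prod h_j^0$. Since $\prod\zeta_j$ equals $\delta(x)/\delta(\mu)$ in the rational case and $\delta(x)$ in the trigonometric case, this is the leading term stated in Theorems \ref{rat} and \ref{trig}.

Formal integration over the orthant commutes with differentiation in $x$. It annihilates $\partial_j(m_je^H)$, because $m_j$ vanishes on the face $a_j=0$. So Theorem \ref{main} gives
\begin{equation}\label{formal}
L_k\I_k=(\lambda,\lambda+2k\rho)\,\I_k.
\end{equation}

We also need to know the nature of the coefficients. The Taylor coefficients of $\varphi-\varphi^0$ at $P^0$ do not depend on $k$. They are rational in $z$ and in $x$, respectively in the $e^{(\omega_i,x)}$. Hence the Taylor coefficients of
$$
\zeta_j^ka_j=\oint_j(z/\zeta_j)^{-k}y_j\,\frac{dz}z
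$$
are polynomial in $k$ and algebraic in $x$, respectively in the $e^{(\omega_i,x)}$, and the linear part does not depend on $k$. Inverting these series, we find that the coefficients of $e^{-(\lambda,x)}\I_k\prod\zeta_j^k$ are also polynomial in $k$ and algebraic in the same variables.

\subsection{Identification of the series}
Consider series of the form
$$
e^{(\lambda,x)}(f_d+f_{d-1}+\dots),
$$
where $f_i$ is homogeneous of degree $i$ in $\lambda$. We assume that each $f_i$ is a polynomial in $\lambda$ with coefficients holomorphic in $x$, divided by a polynomial in $\lambda$ alone.

\begin{lemma}\label{uniq}
If such a series satisfies (\ref{formal}), then $\delta(x)^kf_d$ is a polynomial in $x$.
\end{lemma}

\begin{proof}
The terms of degree $d+1$ in the equation say that $E=(\lambda,\nabla)$ annihilates $\delta^kf_d$. Let $f$ be the numerator of $\delta^kf_d$, and let $e$ be its degree in $\lambda$. For $\xi\in V$ the commutator of $\partial_\xi^\lambda$ and $E$ is $\partial_\xi^x$, which commutes with both of them. So $(\partial^x_\xi)^{e+1}$ is a non-zero multiple of $(\operatorname{ad}E)^{e+1}(\partial^\lambda_\xi)^{e+1}$. The last operator annihilates $f$, since $E$ and $(\partial^\lambda_\xi)^{e+1}$ do.
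\end{proof}

In the rational case the substitution $x\to sx$, $\varphi(z)\to s\varphi(z/s)$ multiplies $t$ by $s$ and $a_j$ by $s^{1-k}$. Therefore
\begin{equation}\label{hom}
\I_k(sx,\lambda)=s^{N(1-k)}\,\I_k(x,s\lambda).
\end{equation}
Let $k=-m$ or $k=m+1$. The series $\delta(\mu)^k\delta(x)^{-k}\delta(\lambda)^{-1}\psi_m$ satisfies (\ref{formal}) and (\ref{hom}) and has the same leading term as $\I_k$. If the difference were non-zero, its leading coefficient $f_d$ would have $d<-N$. By (\ref{hom}), $\delta^kf_d$ would then be homogeneous in $x$ of negative degree $d+N$, contrary to Lemma \ref{uniq}. Thus
\begin{equation}\label{idrat}
\I_k=\delta(\mu)^k\,\delta(x)^{-k}\,\delta(\lambda)^{-1}\,\psi_m,\qquad k=-m,\ m+1.
\end{equation}

In the trigonometric case let $k=-m$. A polynomial in $x$ which is algebraic in the $e^{(\omega_i,x)}$ is constant. So by Lemma \ref{uniq} the leading coefficient of any non-zero linear combination of $\I_{-m}$ and $\Phi_m$, with coefficients depending on $\lambda$ only, is $\delta^m$ times a function of $\lambda$. Subtracting multiples of $\Phi_m$ degree by degree, we get
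\begin{equation}\label{idtrig}
\I_{-m}=\hat C(\lambda)\,\Phi_m
\end{equation}
with a formal series $\hat C$ independent of $x$.

In both cases we conclude that
\begin{equation}\label{joint}
D_q\I_k=q(\lambda+k\rho)\,\I_k
\end{equation}
for $k=-1,-2,\dots$ After multiplication by $\prod\zeta_j^k$, each coefficient of this equation is a polynomial in $k$. Hence (\ref{joint}) holds for all $k\in\C$.

\subsection{Proof of Theorems \ref{rat}, \ref{trig} and their corollaries}
Write $\lambda=\lambda_0+\Lambda\xi$ and $\tau=(\xi,t)$. In the rational case $\lambda_0=0$ and $\xi$ is the given regular vector, and in the trigonometric case $\xi=\rho$. Then
$$
\Psi_k=\int_{-\infty}^{(\xi,x)}e^{\Lambda\tau}I(x,\tau)\,d\tau,\qquad
I(x,\tau)=\int_{S_\tau}e^{(\lambda_0,t)}\,\frac{\Omega_k}{d\tau}.
$$
The critical point is non-degenerate and the dimension is even, so $I$ is holomorphic near $\tau=(\xi,x)$, jointly in $x$ and $\tau$ \cite{AGV}.

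The level sets of $\tau$ form an algebraic family over the space of pairs $(x,\tau)$ in the rational case, and of pairs $(x,e^\tau)$ with $x\in T$ in the trigonometric case. Over a Zariski open set this family is a locally trivial fibration \cite{Ve}. The function $I$ is its period over a compact cycle, with coefficients in a regular connection of rank one. By the regularity theorem \cite{De} it has moderate growth. Thus, locally uniformly in generic $x$, the function $I$ and its derivatives grow along our path at most as a power of $|\tau|$, respectively of $|e^{-\tau}|$. So the integral converges for all $\Lambda>0$ in the rational case and for large $\Lambda$ in the trigonometric case. Its asymptotic expansion as $\Lambda\to+\infty$ is $\I_k$, and it can be differentiated in $x$.

Let $\mathcal D$ be a differential operator in $x$ which depends polynomially on $\Lambda$ and annihilates $\I_k$. We claim that $\mathcal D\Psi_k=0$. Put $\tau=(\xi,x)-s$, differentiate under the integral sign and integrate by parts. This gives
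$$
\mathcal D\Psi_k=e^{\Lambda(\xi,x)}\Big(\pi(x,\Lambda)+\int_0^\infty e^{-\Lambda s}J(x,s)\,ds\Big),
$$
where $\pi$ is a polynomial in $\Lambda$ and $J$ is holomorphic along the whole path, including $s=0$. The asymptotic expansion of the right-hand side vanishes. By Watson's lemma $\pi=0$ and all Taylor coefficients of $J$ at $s=0$ vanish. Hence $J=0$, which proves the claim.

Applying the claim to (\ref{joint}), we see that $\Psi_k$ solves the system (\ref{Bessel}) or (\ref{HOsys}). Since the system is $W$-invariant, so do the functions $\Psi_k(wx,\lambda)$, which are the integrals over $\Gamma_{wx}$. Choose $v\in V$ such that the numbers $(\xi,wv)$, $w\in W$, are distinct. The determinant
$$
\det\big(\partial_v^{\,i}\,\Psi_k(wx,\lambda)\big)_{0\le i<|W|,\ w\in W}
$$
is asymptotic to the product of the non-zero leading terms and the Vandermonde determinant of the numbers $\Lambda(\xi,wv)$. So the $|W|$ solutions are linearly independent for large $\Lambda$, and they form a basis. In the rational case $\Psi_k$ has the homogeneity (\ref{hom}), so independence for large $\Lambda$ implies independence for $\Lambda=1$. This proves both theorems.

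If the series $\I_k$ terminates, as in (\ref{idrat}), then $I$ is a polynomial in $\tau$ and $\Psi_k=\I_k$. This proves Corollary \ref{ratBA}. Finally, by (\ref{idtrig}) the operators $e^{-(\lambda,x)}(\Phi_m\partial_v-\partial_v\Phi_m)$, $v\in V$, annihilate $\I_{-m}$, and they are polynomial in $\Lambda$. So they annihilate $\Psi_{-m}$, which proves Corollary \ref{trigBA}. \qed

\subsection{Proof of Theorem \ref{mon}}
The variety $Y_x$ depends only on $p(x)$, and by \cite{Ve} the spaces (\ref{GM}) form a local system over a Zariski open subset of $V/W$. Given a relative cycle, integrate $e^\tau\Omega_k$ over it. Add the integral over the tail swept out by its boundary as $\tau$ goes from $-c$ to $-\infty$. The tail converges by moderate growth, and by Stokes' theorem the sum depends only on the homology class. This defines a morphism from (\ref{GM}) to the sheaf of holomorphic functions. By Theorem \ref{rat} its image contains all solutions of (\ref{Bessel}), which proves the first claim.

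The monodromy representation of (\ref{Bessel}) depends holomorphically on $k$, and for $k=0$ it is the regular representation of $W$. For small $k$ the algebra $\mathcal H_k$ is semisimple, so the monodromy is its regular representation. The characters of these two representations therefore agree for all $k$. Hence every irreducible $\mathcal H_k$-module is a composition factor of the monodromy. \qed

\section{Examples}

In rank one take $p(v)=v^2$ and $\mu=1$. Then $P(z)=x^2-2tz+z^2$, and $Y_x$ has the coordinates $(z,v)$. Formula (\ref{int}) becomes
$$
\Psi_k=\frac1{2\pi i}\int_{\Gamma_x}\exp\Big(\lambda\,\frac{x^2+z^2-v^2}{2z}\Big)\,z^{-k-1}\,dz\wedge dv,
$$
with the critical point at $z=x$, $v=0$. If we first compute the Gaussian integral over $v$, we get Sommerfeld's integral for a Bessel function of order $k-\frac12$. If we first integrate over the vanishing circle, we get
$$
\Psi_k=x^{-k}\int_{-\infty}^xe^{\lambda t}\,\mathsf P_{-k}(t/x)\,dt\qquad(x<0<\lambda),
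$$
where $\mathsf P_\nu$ is the Legendre function. For $k=-m$ it is a polynomial. In particular,
$$
\Psi_{-1}=\int_{-\infty}^xte^{\lambda t}dt=\frac x\lambda\Big(1-\frac1{\lambda x}\Big)e^{\lambda x},
$$
in agreement with Corollary \ref{ratBA}.

For the icosahedral group $H_3$ the degrees are $2,6,10$. The polynomials $P_1,P_2,P_3$ have $1+5+9=15$ free coefficients, and (\ref{int}) is a $30$-fold integral. For $H_4$ and $E_8$ the dimensions are $120$ and $240$. They do not depend on the multiplicity, which enters only through the factor $\prod z_\alpha^{-k}$. Read from right to left, Corollary \ref{ratBA} evaluates these integrals for integer $k$ in terms of the BA function, which can be computed algebraically by shift operators.

\section{Concluding remarks}

When the roots form two $W$-orbits, the system admits two independent multiplicities, and our formulas cover only the case when they are equal. The obstacle is the cancellation (\ref{twist}), which requires the exponent of $g$ at each $\zeta_j$ to match the multiplicities of all the roots. Euler integrals with two parameters, in particular for $F_4$, remain to be found. We have also not computed the factor $C(\lambda)$ in Corollary \ref{trigBA}.

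For the symmetric group our integral has twice as many variables as the one in \cite{FV}, and it would be interesting to transform one into the other directly. Another natural question is whether the construction extends to the non-Coxeter locus configurations of \cite{CFV}, for which there is no smooth quotient $V/W$.

\end{document}
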